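\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}

\begin{document}
\title[Tilting objects and invertible polynomials]{Monomial modules, tilting objects and invertible polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stable category of maximally graded Cohen-Macaulay modules over any invertible polynomial has a full strong exceptional collection, over any field. This confirms conjectures of Takahashi and Lekili-Ueda. The collection is built explicitly from cyclic modules with monomial relations.
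\end{abstract}

\maketitle

\section{Introduction}

Invertible polynomials \cite{BH, KS} are basic examples in the mirror symmetry of singularities. Their graded Cohen-Macaulay modules are closely tied to weighted projective lines; see \cite{Tak, KLM}. For $x^p+y^q+z^r$, the stable category of these modules has a tilting object in the shape of a cuboid \cite{KLM, FU}. The work \cite{CDR} realizes the same category by grids of monomorphisms, adjoining one pure power at a time. We are concerned with the general case, where the variables are linked to each other and may even form a cycle.

Let $\K$ be a field and $S=\K[x_1,\dots,x_n]$. A \emph{chain} and a \emph{loop} are polynomials of the form
$$x_1^{a_1}x_2+\cdots+x_{n-1}^{a_{n-1}}x_n+x_n^{a_n}\quad\mbox{and}\quad x_1^{a_1}x_2+\cdots+x_{n-1}^{a_{n-1}}x_n+x_n^{a_n}x_1,$$
respectively. Here all $a_j\geq 2$, and $n\geq 2$ for a loop. Following the classification in \cite{KS}, we call $w$ \emph{invertible} if it is a sum of chains and loops in disjoint sets of variables. Its \emph{maximal grading group} $L$ is the abelian group generated by the degrees of the variables and an element $\vec{c}$, subject to the relations that every monomial of $w$ has degree $\vec{c}$. Denote by $\underline{\rm MCM}^L(S/(w))$ the stable category of $L$-graded maximal Cohen-Macaulay modules.

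Lekili and Ueda \cite{LU} conjecture that this category always has a tilting object. A stronger conjecture of Takahashi asks for a full strong exceptional collection; see \cite{Tak, FKK}. Such a collection is known for sums of pure powers \cite{FU, KLM, HIMO}, for chains \cite{HO}, for two variables \cite{HS} and for three variables \cite{Kra}; compare \cite{AT}. Favero, Kaplan and Kelly \cite{FKK} construct a full exceptional collection in general, and obtain a strong one under a Gorenstein hypothesis. To our knowledge, both conjectures have remained open for general loops in four or more variables.

We prove both conjectures; see Section~\ref{sec:inv}.

\begin{alphatheorem}\label{thm:A}
Let $w$ be an invertible polynomial over any field. Then $\underline{\rm MCM}^L(S/(w))$ has a full strong exceptional collection. In particular, it has a tilting object, and there is a triangle equivalence
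$$\underline{\rm MCM}^L(S/(w))\simeq \mathbf{D}^b({\rm mod}\mbox{-}\Lambda)$$
for a finite-dimensional algebra $\Lambda$ whose quiver has no oriented cycles.
\end{alphatheorem}

The essential case is that of a loop; see Theorem~\ref{thm:main}. Our argument also reproves the case of a chain.

\begin{alphatheorem}\label{thm:B}
Let $w$ be a loop. Then $\underline{\rm MCM}^L(S/(w))$ has an explicit full strong exceptional collection of length $a_1a_2\cdots a_n$. Up to degree-shift and suspension, its members are modules $S/I$ with $I$ a monomial ideal, except that for even $n$ one member is a direct summand of such a module in the stable category.
\end{alphatheorem}

The objects are indexed by tilings of the cycle of variables by tiles of length one or two. Modules supported on coordinate subspaces are already used in \cite{HS, Kra, HO}, and such tilings underlie the recursion in \cite{HO}. The proof has two main ingredients. The first is a choice of tiles that depends on the parity of their position. At odd positions we use the modules $\K[x,y]/(y^v,x^{a-1}y)$, suggested by the reflections in \cite{APR}. The second is to record the degree of a morphism by a vector of \emph{carries}, as in positional arithmetic. A carry can be traced backwards around the cycle, and this leaves very few possibilities.

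Section~\ref{sec:MF} contains two lemmas on graded matrix factorizations. In Section~\ref{sec:words}, we introduce tiles and words. We determine the degrees of morphisms between words in Section~\ref{sec:mor}, and prove Theorem~\ref{thm:B} in Section~\ref{sec:main}. The last section contains the proof of Theorem~\ref{thm:A} and two examples.

\section{Graded matrix factorizations}\label{sec:MF}

In this section, we fix the notation and prove two elementary lemmas.

Until Section~\ref{sec:inv}, $w=w_1+\cdots+w_n$ is a chain or a loop, with $w_j=x_j^{a_j}x_{j+1}$. Here $x_{n+1}=1$ for a chain and $x_{n+1}=x_1$ for a loop. The indices are called \emph{sites}. In a loop they are read modulo $n$, and the parity of a site is that of its representative in $\{1,\dots,n\}$. A loop is \emph{even} or \emph{odd} according to the parity of $n$. We write $\one(\cdot)$ for the truth value, $0$ or $1$, of a statement.

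Set $\widetilde{\Gamma}=\ZZ^n\oplus\ZZ s$ and ${\rm deg}(x_j)=e_j$, the $j$-th basis vector. The degrees $\mathbf{m}_j\in\ZZ^n$ of the monomials $w_j$ are linearly independent. For a set $J$ of sites, put
$$w_J=\sum_{j\in J}w_j\quad\mbox{and}\quad \Gamma_J=\widetilde{\Gamma}/\langle \mathbf{m}_j-2s\mid j\in J\rangle.$$
We write $\Gamma$ for $\Gamma_J$ when $J$ contains all sites. Then $L$ is the subgroup of index two in $\Gamma$ generated by the $e_j$ and $\vec{c}=2s$. There is a homomorphism $\Gamma\rightarrow\mathbb{Q}$ that is positive on $s$ and on all $e_j$. Hence the homogeneous components of $S$ are finite-dimensional. The group $\Gamma/\ZZ s$ is finite cyclic. It is generated by $e_1$ for a chain, and by any $e_j$ for a loop.

A \emph{factorization} of $w_J$ is a $\Gamma_J$-graded free $S$-module $P$ of finite rank, together with an endomorphism $D$ of degree $s$ satisfying $D^2=w_J$. Factorizations form a triangulated homotopy category, whose suspension $[1]$ is the degree-shift by $s$. Denote by $\HH(P,Q)$ the cohomology of $\Hom_S(P,Q)$, so that $\HH(P,Q)_{hs}=\Hom(P,Q[h])$. For disjoint $J$ and $J'$, the tensor product of factorizations of $w_J$ and $w_{J'}$ is a factorization of $w_{J\cup J'}$. It is exact in each variable.

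We use the following standard facts for nonempty $J$; see \cite{Eis, Buc, Orl, Dyc}. The homotopy category is equivalent to the graded singularity category of $S/(w_J)$. For $w$ itself it is thus equivalent to $\underline{\rm MCM}^L(S/(w))$. A finitely generated graded $S/(w_J)$-module $M$ is represented by any finite free $S$-resolution, equipped with a system of higher homotopies for $w_J$. Short exact sequences of modules give exact triangles, and $\HH(P,M)$ is naturally the cohomology of $\Hom_S(P,M)$. Finally, $P$ is zero in the homotopy category if and only if $\HH(P,\K)=0$.

A factorization is \emph{multigraded} if it is $\widetilde{\Gamma}$-graded and $D=D_0+\sum_jD_j$, where $D_0$ has degree $s$ and $D_j$ has degree $\mathbf{m}_j-s$. For multigraded factorizations $P$ and $Q$ of the same polynomial, denote by $\HH_J(P,Q)$ the cohomology formed with $D_0+\sum_{j\in J}D_j$ in place of $D$. It is graded by $\Gamma_J$.

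\begin{lem}\label{lem:filt}
If $J\subseteq J'$ and $\gamma\in\Gamma_{J'}$, then $\dim\HH_{J'}(P,Q)_\gamma\leq\dim\HH_J(P,Q)_\gamma$.
\end{lem}

\begin{proof}
Choose a homomorphism $\lambda\colon\widetilde{\Gamma}\rightarrow\mathbb{Q}$ with $\lambda(s)=0$ and $\lambda(\mathbf{m}_j)=\one(j\notin J)$. Filter $\Hom_S(P,Q)$ by $\lambda$. This filtration is finite in each degree $\gamma$, and the associated graded complex computes $\HH_J(P,Q)$.
\end{proof}

Denote by $K(y,g)$ the factorization $S\oplus S\theta$ of $yg$ with differential $y\partial_\theta+g\theta$. The next lemma is a form of the exclusion of a variable in \cite{KR}.

\begin{lem}\label{lem:excl}
Let $y$ be one of the variables and $G$ a factorization of $f$. Set $f'=(f-f|_{y=0})/y$. Then $K(y,g)\otimes G\simeq K(y,g+f')\otimes G|_{y=0}$, where $G|_{y=0}$ is obtained by setting $y=0$ in the matrix of $G$.
\end{lem}

\begin{proof}
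Write the differential of $G$ as $D'+yD''$, with $D'$ free of $y$. Then $D'D''+D''D'+yD''^2=f'$. Consequently, conjugation by $1+\theta D''$ turns $D'+y\partial_\theta+(g+f')\theta$ into $D'+yD''+y\partial_\theta+g\theta$.
\end{proof}

\section{Tiles and words}\label{sec:words}

In this section, we construct the objects of the exceptional collection. When a site $j$ is fixed, we write
$$x=x_j,\quad y=x_{j+1},\quad z=x_{j+2},\quad a=a_j,\quad b=a_{j+1}.$$

For $1\leq q-p\leq a$, the \emph{chord} $[p,q]$ at $j$ is the factorization $(x^{q-p},x^{a-q+p}y)$ of $w_j$ on $S(pe_j+s)\oplus S(qe_j)$. It represents $S/(x^{q-p})(qe_j)$. Set
$$N_m=[0,m],\qquad N_0=0,\qquad E_u=[u-1,u].$$
The \emph{domino} $R_qE_u$ at $(j,j+1)$ is the factorization $(y,\,x^a+y^{b-1}z)$ of $w_j+w_{j+1}$ that represents $S/(y)(qe_j+ue_{j+1})$. Its complex $D_0$ is the tensor product of $R_q=\K[x](qe_j)$, called the \emph{head}, and the complex of $E_u$ at $j+1$, called the \emph{tail}. Since $\mathbf{m}_j=2s$, we have
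\begin{equation}\label{equ:carry}
R_{q+a}E_{u+1}\simeq R_qE_u[2].
\end{equation}

For $1\leq v\leq b$, the \emph{block} $F_v$ at $(j,j+1)$ is the factorization of $w_j+w_{j+1}$ given by
\begin{align*}
Df_0&=y^{b-v}zf_1+xf_2,& Df_1&=y^vf_0+xyf_3,\\
Df_3&=x^{a-1}f_1-y^{v-1}f_2,& Df_2&=x^{a-1}yf_0-y^{b-v+1}zf_3.
\end{align*}
Here $f_0,f_1,f_2,f_3$ generate $S(\gamma)$ for $\gamma=(a-1)e_j+ve_{j+1}$, $(a-1)e_j+s$, $(v-1)e_{j+1}+s$ and $2s$, respectively. It represents the module $S/(y^v,x^{a-1}y)$, generated by $f_0$. Chords, dominoes and blocks are multigraded.

\begin{lem}\label{lem:tri}
There are exact triangles
\begin{align}
&[p,q]\longrightarrow[p,r]\longrightarrow[q,r],\label{T1}\\
&R_{q-1}E_u\longrightarrow R_qE_u\longrightarrow E_q\otimes E_u,\label{T2}\\
&N_{a-1}\otimes N_{v-1}\longrightarrow F_v\longrightarrow R_{a-1}E_v,\label{T3}\\
&R_0E_v\longrightarrow F_v\longrightarrow N_{a-1}\otimes N_v.\label{T4}
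\end{align}
\end{lem}

\begin{proof}
Each comes from a short exact sequence of cyclic modules. The submodule is generated by $x^{r-q}$, $x$, $y$ and $x^{a-1}$, respectively.
\end{proof}

A chord of length $a$ absorbs the factor that follows it.

\begin{lem}\label{lem:absorb}
Let $C=[q,q+a]$ be a chord at $j$. If $w$ is a chain and $j=n$, then $C\simeq0$. Otherwise, for a second factor starting at $j+1$ and not covering $j$, we have
\begin{enumerate}
\item $C\otimes[p',q']\simeq R_qE_{q'}[1]\oplus R_qE_{p'}[2]$, provided that $q'-p'<b$;
\item $C\otimes R_{q'}E_v\simeq R_qE_{q'}[1]\otimes E_v$;
\item $C\otimes F_v\simeq (R_qE_{b-1}[1]\otimes N_v)\oplus(R_qE_0[2]\otimes N_{v-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case, the differential of $C$ has the entry $1$. Otherwise, $C=K(y,x^a)(qe_j)[1]$. Apply Lemma~\ref{lem:excl}, and set $y=0$ in the matrix of the second factor.
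\end{proof}

For $0\leq i\leq a-1$, put $\epsilon=\one(i=0)$. We normalize heads and tails as follows:
$$H^+=R_0[1],\qquad H^-=R_{a-1},\qquad T_i^+=E_i[\epsilon],\qquad T_i^-=E_{i+1}[\epsilon-1].$$
In each of these symbols, $a$ is the exponent of the site where the symbol stands. The complex $D_0$ of $F_v$ is an extension of two \emph{pieces}
\begin{equation}\label{equ:pieces}
H^-\otimes N_v\quad\mbox{and}\quad H^+\otimes N_{v-1},
\end{equation}
spanned by $f_0,f_1$ and by $f_2,f_3$, respectively.

\begin{defn}
A \emph{tile} is one of the following factorizations:
\begin{enumerate}
\item a \emph{monomer} $N_m$ at any site $j$, with $1\leq m<a_j$;
\item a block $F_v$ at $(j,j+1)$, with $j$ odd and $j<n$;
\item an \emph{up domino} $H^+T_i^+$ at $(j,j+1)$, with $j$ even, and $j<n$ if $w$ is a chain;
\item a \emph{down domino} $H^-T_i^-$ at $(n,1)$, if $w$ is an odd loop.
\end{enumerate}
A \emph{word} is a tensor product of tiles that covers every site exactly once. For an odd loop, we also count
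$$Z=T^-_{a_1-1}\otimes H^+T^+_{a_3-1}\otimes H^+T^+_{a_5-1}\otimes\cdots\otimes H^+T^+_{a_n-1}$$
as a word. Its first factor is a chord at site $1$. We call it a tail, although it belongs to no domino.
\end{defn}

Tails stand only at odd sites. Every word is a factorization of $w$, and represents a module $S/I$ with $I$ monomial, up to degree-shift and suspension. Every word is nonzero, since each of its factors has nonzero cohomology modulo the variables.

For an even loop, three words play a special role:
$$X_0=\bigotimes_{j\ {\rm even}}H^+T_0^+,\qquad X_1=\bigotimes_{j\ {\rm even}}H^+T^+_{a_{j+1}-1},\qquad Y=\bigotimes_{j\ {\rm odd}}F_{a_{j+1}}.$$

\begin{lem}\label{lem:count}
A loop has $a_1\cdots a_n+(-1)^n$ words other than $Z$.
\end{lem}

\begin{proof}
There are $a_j-1$ tiles at $j$ and $a_{j+1}$ tiles at $(j,j+1)$. So the number is the trace of the product of the matrices $\left(\begin{smallmatrix}a_j-1&1\\ a_j&0\end{smallmatrix}\right)$. These have determinant $-a_j$, and the common eigenvector $(1,1)^{\rm t}$ with eigenvalue $a_j$.
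\end{proof}

\section{Morphisms between words}\label{sec:mor}

In this section, we prove that morphisms between words occur only in degree zero, unless the source is $X_0$; see Proposition~\ref{prop:deg}.

We begin with one site. Write $(\delta;d)$ for the degree $\delta e_j+ds$. Over $\K[x]$, the complex $\Hom([p,q],[p',q'])$ formed with $D_0$ has one-dimensional cohomology
\begin{align*}
&\mbox{in degree }(\delta;0)\mbox{ if }p\leq p'+\delta<q\leq q'+\delta,\\
&\mbox{in degree }(\delta;1)\mbox{ if }p'+\delta<p\leq q'+\delta<q,
\end{align*}
and no other cohomology. The same holds for $R_q$, regarded as $[-\infty,q]$. This gives the two tables below.

In the first table, each $\delta$ occurs at most once, and always $d=\one(\delta<0)$. The last two rows are used only for $m<a$.
\begin{equation}\label{tab:1}
\begin{array}{cc|l}
\mbox{source}&\mbox{target}&\mbox{possible }\delta\\ \hline
N_m&N_{m'}&-m'\leq\delta<m,\mbox{ with }\delta=0\mbox{ if and only if }m\leq m'\\
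N_m&H^+&0\leq\delta<m\\
H^+&N_m&-m\leq\delta<0\\
N_m&H^-&1-a\leq\delta\leq m-a\\
H^-&N_m&a-1-m\leq\delta\leq a-2
\end{array}
\end{equation}
Against a tail, a monomer $N_m$ behaves as $R_m\oplus H^+$, and $H^-=R_{a-1}$. So the following degrees $(\delta;d)$ suffice, where $1\leq q<a$ and $\epsilon=\one(i=0)$.
\begin{equation}\label{tab:2}
\begin{array}{c|cc}
(\mbox{source},\mbox{target})&T=T_i^+&T=T_i^-\\ \hline
(R_q,T)&(q-i;\,-\epsilon)&(q-i-1;\,1-\epsilon)\\
(H^+,T)&(-i;\,1-\epsilon)&(-i-1;\,2-\epsilon)\\
(T,R_q)&(i-1-q;\,1+\epsilon)&(i-q;\,\epsilon)\\
(T,H^+)&(i-1;\,\epsilon)&(i;\,\epsilon-1)
\end{array}
\end{equation}
Two tails $T_i^\pm$ and $T_{i'}^\pm$ of the same sign give the two degrees
\begin{equation}\label{equ:TT}
(i-i';\,\epsilon-\epsilon')\quad\mbox{and}\quad(i-i'-1;\,\epsilon-\epsilon'+1),
\end{equation}
where $\epsilon'=\one(i'=0)$.

For two tiles at the same sites $(j,j+1)$, we use $\HH_{\{j\}}$ over $\K[x,y]$. For two dominoes, it is a shift of $\K[x]/(x^a)$. Thus the heads contribute the degrees $(\delta;0)$ with $0\leq\delta<a$, and the tails contribute only the first degree in \eqref{equ:TT}. For two blocks, write $(\delta,\delta';d)$ for $\delta e_j+\delta'e_{j+1}+ds$.

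\begin{lem}\label{lem:FF}
The space $\HH_{\{j\}}(F_v,F_{v'})$ has a homogeneous basis whose degrees have representatives $(\delta,\delta';d)$ with
$$1-a\leq\delta\leq a-2,\qquad -b\leq\delta'<b,\qquad d=\one(\delta<0)+\one(\delta'<0),$$
and with the following properties.
\begin{enumerate}
\item If $\delta'=-b$, then $v'=b$ and $\delta<0$. If $\delta'=b-1$, then $\delta\geq0$.
\item If $(\delta,\delta')=(0,0)$, then $v\leq v'$.
\item Each of the pairs $(0,0)$ and $(-1,-b)$ occurs at most once.
\end{enumerate}
\end{lem}

\begin{proof}
We work with factorizations of $x^ay$, obtained by setting $z=0$. By Lemma~\ref{lem:filt}, \eqref{equ:pieces} and \eqref{tab:1}, the degrees of $\HH_{\{j\}}(N_{a-1}\otimes N_u,F_{v'})$ belong to the following list $\mathcal{L}_u$. Either $0\leq\delta\leq a-2$ and $\delta'$ comes from $(N_u,N_{v'-1})$, or $1-a\leq\delta<0$ and $\delta'$ comes from $(N_u,N_{v'})$. In both cases, $d=\one(\delta<0)+\one(\delta'<0)$.

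Let $M=\K[x,y]/(y^{v'},x^{a-1}y)$. The space $\HH_{\{j\}}(R_qE_v,F_{v'})$ is the cohomology of the periodic complex on $M$ with the maps $y$ and $x^a$. We have $\ker x^a=yM$. A basis of $\ker y/x^aM$ is given by $x^iy^{v'-1}$ for $0\leq i\leq a-2$, together with $x^{a-1}$. The corresponding degrees are
\begin{equation}\label{equ:RF}
(q-a+1+i,\,v-1;\,0)\quad\mbox{and}\quad(q,\,v-v';\,0).
\end{equation}

By \eqref{T3}, the degrees in question are among $\mathcal{L}_{v-1}$ and \eqref{equ:RF} with $q=a-1$. We represent the last one by $(-1,v-v'-1;2)$. This list has all the stated properties, except that the last degree has the wrong $d$ when $v>v'$.

By \eqref{T4}, the degrees are also among $\mathcal{L}_v$ and \eqref{equ:RF} with $q=0$. In this second list we have $1-a\leq\delta\leq a-2$, and $d\leq1$ whenever $\delta'\geq0$. Hence the exceptional degree does not occur when $v>v'$.
\end{proof}

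Now fix two words $U$ and $V$. A domino is \emph{shared} if both words have a domino at the same two sites, and likewise for blocks. Let $J$ be the set of first sites of the shared dominoes and blocks. We compute $\HH_J(U,V)$ by the K\"unneth formula, after replacing each unshared block by its two pieces \eqref{equ:pieces}. This replacement can only enlarge the cohomology. Every factor is then one of those described above. The second degree in \eqref{equ:TT} is needed only at site $1$, when $U$ or $V$ is $Z$.

A product of basis elements has a degree $\sum_j(\delta_je_j+d_js)$. For a shared block, we take $d_j=\one(\delta_j<0)$ at both sites. We call such a product a \emph{term} if its degree lies in $\ZZ s\subseteq\Gamma$. This means that
\begin{equation}\label{equ:k}
\delta_j=a_jk_j+k_{j-1}\quad\mbox{for all }j,
\end{equation}
for a unique vector $k=(k_j)$ of integers, the \emph{carries}. For a chain, we set $k_j=0$ for $j\leq0$. The degree of the term is then $hs$, where
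$$h=\sum_jd_j+2\sum_jk_j$$
is called its \emph{weight}. By Lemma~\ref{lem:filt}, $\dim\Hom(U,V[h])$ is at most the number of terms of weight $h$. A term is \emph{straight} if $k=0$.

The following facts are read off from the lists above.
\begin{enumerate}
\item[(a)] We have $-a_j\leq\delta_j<a_j$ for all $j$.
\item[(b)] If $V$ has an up domino at $(j,j+1)$, then $\delta_j\geq0$.
\item[(c)] If $U$ has an up domino at $(j,j+1)$ and $V$ does not, then $\delta_j<0$.
\item[(d)] If $V$ has a down domino and $U$ does not, then $\delta_n<0$.
\end{enumerate}

\begin{lem}\label{lem:small}
All carries lie in $\{-1,0,1\}$. Every carry $1$ is preceded by $-1$, and no two consecutive carries equal $-1$.
\end{lem}

\begin{proof}
Let $M=\max(0,k_1,\dots,k_n)$ and $M'=\max(0,-k_1,\dots,-k_n)$. By (a), \eqref{equ:k} and $a_j\geq2$, we have $2M-1\leq M'$ and $2M'-2\leq M$. Hence $M,M'\leq1$. The other statements follow from (a) and \eqref{equ:k}.
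\end{proof}

The next lemma traces a carry backwards.

\begin{lem}\label{lem:back}
Assume that $V\neq Z$ and $k_j=-1$. Then $k_{j-2}=-1$, except possibly in the following case: $w$ is an odd loop, $j=2$, $k_1=k_n=0$, $U$ has a tail at $1$, and $V$ has a block at $(1,2)$.
\end{lem}

\begin{proof}
If $k_{j-1}=1$, apply Lemma~\ref{lem:small}. Otherwise $k_{j-1}=0$, so that $\delta_j=-a_j$ and $\delta_{j-1}=k_{j-2}$. It suffices to show that $\delta_{j-1}<0$. The value $\delta_j=-a_j$ arises in only three ways.

First, the pair at $j$ may be $(T_0^+,R_{a_j-1})$. Then (c) applies at $j-1$.

Second, $V$ may have the tail $T^-_{a_1-1}$ at $j=1$, in an unshared domino. Then (d) applies.

Third, $j$ may be even, with the block $F_{a_j}$ of $V$ at $(j-1,j)$. If the block is shared, Lemma~\ref{lem:FF} gives $\delta_{j-1}<0$. Otherwise the term uses the piece $H^-\otimes N_{a_j}$. The tables with target $H^-$ give $\delta_{j-1}<0$, unless the source is $T^-_{a_1-1}$ and $\delta_{j-1}=0$. This is the exceptional case.
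\end{proof}

\begin{prop}\label{prop:deg}
Let $U$ and $V$ be words with $U\neq X_0$. Then every term has weight zero. A term that is not straight is of one of the following two kinds.
\begin{enumerate}
\item The loop is even, $V=Y$, and $k_j=-\one(j\mbox{ is even})$. Every tail of $U$ is of the form $T^+_{a_j-1}$.
\item The loop is odd, $U$ has a tail at $1$, and $V$ has a block at $(1,2)$.
\end{enumerate}
Moreover, if there is a term and $V$ has a down domino, then so does $U$. If there is a term and $V=Z$, then $U$ has a tail at $1$.
\end{prop}

\begin{proof}
We assume that $V\neq Z$ in the first two steps.

\emph{Step 1. The carries.} For a chain, Lemmas~\ref{lem:back} and~\ref{lem:small} give $k=0$. So let $w$ be a loop and $k\neq0$.

For an odd loop, tracing backwards from a carry $-1$ must end in the exceptional case of Lemma~\ref{lem:back}, since otherwise all carries would be $-1$. Hence $k_1=k_n=0$ and we are in case (2). The carries $-1$ stand exactly at $2,4,\dots,2r$ for some $r\geq1$.

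For an even loop, the carries $-1$ fill all sites of one parity. Suppose that these are the odd sites, and let $j$ be odd. If $k_{j-1}=0$, then $U$ has the tail $T_0^+$ at $j$, as in the proof of Lemma~\ref{lem:back}. If $k_{j-1}=1$, then $\delta_{j-1}=a_{j-1}-1$ and $\delta_{j-2}<0$. This cannot come from a shared block, by Lemma~\ref{lem:FF}. Nor can it come from a piece $H^-\otimes N_{a_{j-1}}$ of $U$, because the source $H^-$ gives $\delta_{j-2}\geq0$ against monomers and tails $T^+$. So there is a shared domino at $(j-1,j)$, and $\delta_j=1-a_j$ again forces the tail of $U$ to be $T_0^+$. Thus $U=X_0$, which is excluded.

In both cases, the carries $-1$ therefore stand at even sites. Suppose that $k_j=1$. Then $j$ is odd, $k_{j-1}=-1$ and $\delta_j=a_j-1$. In an odd loop, $j$ is neither $1$ nor $n$. The lists show that $V$ has the tail $T_0^+$ at $j$. This contradicts (b) at $j-1$. So all carries lie in $\{0,-1\}$.

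If $k_j=-1$, we now have $\delta_j=-a_j$, so $V$ has the block $F_{a_j}$ at $(j-1,j)$. For an even loop, this gives $V=Y$. A tail of $U$ at $j-1$ then meets $H^-$ with $\delta_{j-1}=-1$, and so equals $T^+_{a_{j-1}-1}$. This is case (1).

Finally, suppose that $V$ has a down domino and $U$ does not. By (d), we have $k_{n-1}=-1$. Then $V$ has a block at $(1,2)$, which is impossible.

\emph{Step 2. The weight.} Each carry $k_j=-1$ makes exactly $\delta_j$ and $\delta_{j+1}$ negative. So it suffices to prove that $d_j=\one(\delta_j<0)$ at every site. This holds at sites without tails. Let $j$ carry a tail of $U$ or $V$. Then $j$ is odd and $\delta_j=k_{j-1}$.

Suppose that $\delta_j=-1$. Then $V$ has a block at $(j-2,j-1)$, and no tail at $j$. In \eqref{tab:2}, the pair is $(T_q^+,R_q)$ or $(T_0^+,H^+)$. Both have $d_j=1$.

Suppose that $\delta_j=0$. A shared domino gives $d_j=0$. An unshared up domino at $(j-1,j)$ belongs to $V$, by (c) and $\delta_{j-1}=0$. The pair is then $(R_q,T_q^+)$ or $(H^+,T_0^+)$. By Step~1, an unshared tail $T^-$ belongs to $U$ alone. The pair is then $(T_q^-,R_q)$ or $(T_0^-,H^+)$. All four pairs have $d_j=0$.

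\emph{Step 3. The case $V=Z$.} The lists give $\delta_j\geq0$ at even sites, $1-a_j\leq\delta_j\leq0$ at odd sites $j\geq3$, and $\delta_1\leq0$. Hence a carry $-1$ can stand only at an odd site $j$. If $j<n$, it forces $k_{j+1}=1$ and $k_{j+2}=-1$. If $j\geq3$, it forces $k_{j-1}=1$ and $k_{j-2}=-1$. We would obtain $k_n=k_1=-1$, contrary to Lemma~\ref{lem:small}. So $k=0$.

Now $\delta_1=0$ forces the tail $T^-_{a_1-1}$ in $U$, with $d_1=0$. At any other odd site, we have a shared domino or the pair $(R_{a_j-1},T^+_{a_j-1})$. Again $d_j=0$, so the weight is zero.
\end{proof}

\begin{lem}\label{lem:straight}
There is at most one straight term from a word to itself. The straight terms between distinct words other than $Z$ form no oriented cycle. A straight term from $U$ to $V$ exists only if every up domino of $U$ occurs in $V$, with the same tail.
\end{lem}

\begin{proof}
For a straight term, all $\delta_j$ vanish. The first statement follows from the lists, and the last from (c) and \eqref{equ:TT}. By (c) and (d), the number of up dominoes minus the number of down dominoes does not decrease. If it is unchanged, then both words have the same dominoes.

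In this case, give $N_m$ the height $m$, and give $F_v$ at $(j,j+1)$ the height $a_j-1+v-\frac12$. A straight term requires $m\leq m'$ for $N_m\rightarrow N_{m'}$, and $v\leq v'$ for $F_v\rightarrow F_{v'}$. It requires $v<v'$ for $N_m\otimes N_v\rightarrow F_{v'}$. For $F_v\rightarrow N_m\otimes N_{v'}$, it requires $m=a_j-1$ and $v\leq v'$. So the total height increases strictly between distinct words.
\end{proof}

\section{The main result}\label{sec:main}

In this section, we assemble the words into a full strong exceptional collection. Recall that a sequence $(C_1,\dots,C_\mu)$ is \emph{strong exceptional} if $\End(C_i)=\K$, $\Hom(C_i,C_j)=0$ for $i>j$, and $\Hom(C_i,C_j[h])=0$ for all $i,j$ and all $h\neq0$. It is \emph{full} if it generates the triangulated category.

We first treat the special words of an even loop. Put
$$\bar{Y}=\bigotimes_{j\ {\rm odd}}N_{a_j-1}\otimes N_{a_{j+1}}.$$
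By Lemma~\ref{lem:absorb}(1), $\bar{Y}$ is the direct sum of all words formed by up dominoes with tails $T_0^+$ or $T^+_{a_j-1}$. In particular, $X_0$ and $X_1$ are direct summands.

\begin{lem}\label{lem:split}
We have $Y\simeq X_1\oplus Y'$, where $\End(Y')=\K$ and $\Hom(Y',X_1)=0$.
\end{lem}

\begin{proof}
Up to a degree-shift, $Y$ represents $S/I$, where $I$ is generated by $x_{j+1}^{a_{j+1}}$ and $x_j^{a_j-1}x_{j+1}$ for odd $j$. Up to a shift, $X_1$ is the tensor product of the $K(x_j,g_j)$ for odd $j$, where
$$g_j=x_{j-1}^{a_{j-1}}+x_j^{a_j-1}x_{j+1}\in I.$$
Let $\varphi\colon X_1\rightarrow S/I$ send the product of all the elements $\theta$ to $1$, and the other basis elements to $0$. It is a cocycle because $g_j\in I$. It has degree zero in $\HH(X_1,Y)$, since
$$\sum_{j\ {\rm odd}}\big((a_j-2)e_j+2s\big)=\sum_{j\ {\rm odd}}\big((a_j-1)e_j+a_{j+1}e_{j+1}\big)\quad\mbox{in }\Gamma.$$

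Consider the surjections from $S/I$ to the module $\bar{Y}$ and then to $\K$. The composite of $\varphi$ with both is nonzero, because $\Hom_S(X_1,\K)$ has zero differential. So $X_1\rightarrow Y\rightarrow\bar{Y}$ is nonzero. By Proposition~\ref{prop:deg} and Lemma~\ref{lem:straight}, $\End(X_1)=\K$ and $X_1$ has no nonzero morphism to the other summands of $\bar{Y}$. Hence $\varphi$ is a split monomorphism.

Its complement $Y'$ is nonzero, since the differentials of $Y$ and $X_1$ vanish modulo the variables and $Y$ has the larger rank. By Proposition~\ref{prop:deg} and Lemma~\ref{lem:FF}(3), we have $\dim\End(Y)\leq2$. The statements follow.
\end{proof}

Denote by $\mathcal{C}(w)$ the set of all words if $w$ is a chain or an odd loop. For an even loop, let $\mathcal{C}(w)$ consist of $Y'$ and all words other than $X_0$ and $Y$.

\begin{prop}\label{prop:strong}
The set $\mathcal{C}(w)$ can be ordered into a strong exceptional collection.
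\end{prop}

\begin{proof}
By Proposition~\ref{prop:deg} and Lemmas~\ref{lem:straight} and~\ref{lem:split}, morphisms occur only in degree zero, and each member has endomorphism ring $\K$. It remains to exclude oriented cycles of nonzero morphisms between distinct members. For a chain, this is Lemma~\ref{lem:straight}.

For an odd loop, put the words with a down domino first, then $Z$, and then the other words. By Proposition~\ref{prop:deg}, no morphism goes backwards between these three classes, and all terms within a class are straight. So Lemma~\ref{lem:straight} applies.

For an even loop, a shortest cycle has the form
$$Y'\rightarrow U_1\rightarrow\cdots\rightarrow U_t\rightarrow Y',$$
where the $U_i$ are words other than $Y$. All arrows except the last come from straight terms, so the last does not. By Proposition~\ref{prop:deg}(1), $U_t$ has no tail $T_0^+$. By Lemma~\ref{lem:straight}, neither has $U_1$.

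Consider the straight term from $Y$ to $U_1$ at $(j,j+1)$, with $j$ odd. Either $U_1$ has the same block there, or the term uses the piece $H^-\otimes N_{a_{j+1}}$. In the second case, $U_1$ has a head at $j+1$, and therefore no block at $(j+2,j+3)$. Since $U_1\neq Y$, the second case occurs for some odd $j$, and hence for all of them. Thus $U_1=X_1$, which contradicts Lemma~\ref{lem:split}.
\end{proof}

We turn to generation. Denote by $\mathcal{T}$ the thick subcategory generated by $\mathcal{C}(w)$.

\begin{lem}\label{lem:X0}
Every word belongs to $\mathcal{T}$.
\end{lem}

\begin{proof}
Only the word $X_0$ of an even loop needs an argument. Let $G$ be obtained from $Y$ by replacing some, but not all, blocks $F_b$ by $N_{a-1}\otimes N_b$. Apply Lemma~\ref{lem:absorb}(1) and (3) as long as a chord of full length remains. Each step creates a domino, so the process ends with a direct sum of words. A block that is consumed leaves either a tail $T^+_{a-1}$ or a monomer $N_{b-1}$. Hence none of these words is $X_0$, and $G\in\mathcal{T}$.

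By \eqref{T4}, $\bar{Y}$ is therefore isomorphic, modulo $\mathcal{T}$, to a suspension of $\bigotimes_{j\ {\rm odd}}R_0E_{a_{j+1}}$. The relations $\mathbf{m}_j=2s$ identify this object, up to suspension, with $\bigotimes R_{-1}E_0$ and then with $\bigotimes R_{a_j-1}E_1$. By \eqref{T3}, the latter is the word $\bigotimes F_1$. So $\bar{Y}$ and its summand $X_0$ belong to $\mathcal{T}$.
\end{proof}

An \emph{edge word} is a tensor product, covering each site once, of factors of the following forms:
\begin{itemize}
\item $E_u$ at any site $j$, with $1\leq u<a_j$;
\item $R_0E_u$ at $(j,j+1)$, with $j$ even and $0\leq u<a_{j+1}$;
\item $R_{a_j-1}E_u$ at $(j,j+1)$, with $j$ odd and $1\leq u\leq a_{j+1}$.
\end{itemize}
Denote by $\mathcal{T}'$ the thick subcategory generated by the edge words, together with $Z$ for an odd loop. By Lemma~\ref{lem:X0}, \eqref{T1} and \eqref{T3}, we have $\mathcal{T}'\subseteq\mathcal{T}$.

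Take an edge word with a factor of the first form at $j$. Replace this factor by $E_{a_j}$ if $j$ is even, and by $E_0$ if $j$ is odd. We say that the result has a \emph{defect} at $j$.

\begin{lem}\label{lem:defect}
Let $G$ have a defect at $j$. For an odd loop, assume that $j$ is odd, or $j=2$, or $G$ has no domino at $(n,1)$. Then $G\in\mathcal{T}'$.
\end{lem}

\begin{proof}
By \eqref{T1}, we may replace the defect by $C=[0,a]$ if $j$ is even, and by $C=[-1,a-1]$ if $j$ is odd. At the end of a chain, $C$ vanishes. Otherwise, Lemma~\ref{lem:absorb} and \eqref{equ:carry} give the following, up to suspensions of the summands:
\begin{align*}
j\mbox{ even}:&\quad C\otimes E_u\simeq R_0E_u\oplus R_0E_{u-1},&& C\otimes R_{b-1}E_v\simeq R_0E_{b-1}\otimes E_v;\\
j\mbox{ odd}:&\quad C\otimes E_u\simeq R_{a-1}E_{u+1}\oplus R_{a-1}E_u,&& C\otimes R_qE_v\simeq R_{a-1}E_{q+1}\otimes E_v.
\end{align*}
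So we either obtain edge words, or the defect moves to $j+2$ and the domino at $(j+1,j+2)$ is traded for one at $(j,j+1)$. For a chain or an even loop, we conclude by induction on the number of dominoes starting at sites of the other parity than $j$.

Let the loop be odd. An even defect can move beyond $n-1$ only through a domino at $(n,1)$, and this leaves $E_v$ at site $1$ with $1\leq v\leq a_1$. If the defect started at $2$, the result is an edge word or a suspension of $Z$. An odd defect can move beyond $n$ only through a domino at $(1,2)$. The result is then an edge word, or has a defect at $2$.
\end{proof}

\begin{prop}\label{prop:gen}
The subcategory $\mathcal{T}$ coincides with the thick subcategory generated by the modules $\K(\gamma)$, for $\gamma\in\Gamma$.
\end{prop}

\begin{proof}
Every domino is a direct summand of a product of chords, by Lemma~\ref{lem:absorb}(1). By \eqref{T1} and \eqref{T3}, every word therefore lies in the thick subcategory generated by the $\K(\gamma)$.

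Conversely, the edge word $E_1\otimes\cdots\otimes E_1$ is a degree-shift of $\K$. So it suffices to show that $\mathcal{T}'$ is closed under the degree-shift by one generator of the finite cyclic group $\Gamma/\ZZ s$.

We first make an observation. Let $G$ be an edge word in which a factor starts at the odd site $j$. For an odd loop, assume that $G$ has no domino at $(n,1)$. Then $G(-e_j)\in\mathcal{T}'$. Indeed, if the factor is $E_u$, then $G(-e_j)$ is an edge word or has a defect at $j$. If it is $R_{a-1}E_v$, then \eqref{T2} relates $R_{a-2}E_v$ to $R_{a-1}E_v$ and $E_{a-1}\otimes E_v$. The latter gives an edge word or a defect at $j+1$. Lemma~\ref{lem:defect} applies in both cases. For a chain, we take $j=1$ and are done.

For a loop, we use the generator $e_2$. Let $G$ be an edge word. There are three cases.
\begin{itemize}
\item If $G$ has a one-site factor at $2$, then $G(e_2)$ is an edge word or has a defect at $2$.
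\item If $G$ has $R_0E_u$ at $(2,3)$, then \eqref{T2} relates $R_1E_u$ to $R_0E_u$ and $E_1\otimes E_u$. The latter gives an edge word or a defect at the odd site following $2$.
\item If $G$ has $R_{a_1-1}E_v$ at $(1,2)$, then $G(e_2)$ is an edge word unless $v=a_2$. In that case $G(e_2)\simeq G'(-e_3)[2]$, where $G'$ has $R_{a_1-1}E_1$ at $(1,2)$. The observation applies to $G'$.
\end{itemize}

It remains to treat $Z(e_2)$ for an odd loop. Up to suspension, write $Z=E_{a_1}\otimes R_0E_{a_3-1}\otimes G$. By \eqref{T2} at $(2,3)$ and then at $(1,2)$, it suffices to show that $R_{a_1}E_1\otimes E_{a_3-1}\otimes G$ lies in $\mathcal{T}'$. By \eqref{equ:carry} and Lemma~\ref{lem:absorb}(2), this object is a suspension of $[0,a_1]\otimes R_0E_{a_3-1}\otimes G$. By \eqref{T1}, the latter is built from $Z$ and edge words.
\end{proof}

\begin{thm}\label{thm:main}
Let $w$ be a chain or a loop. Then $\mathcal{C}(w)$ is a full strong exceptional collection in $\underline{\rm MCM}^L(S/(w))$. For a loop, it has $a_1\cdots a_n$ members.
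\end{thm}

\begin{proof}
The collection is strong exceptional by Proposition~\ref{prop:strong}, and its length is given by Lemma~\ref{lem:count}. Let $P$ be any factorization. Since $\HH(P,\K)$ is finite-dimensional, so is $\HH(P,C)$ for each $C\in\mathcal{C}(w)$, by Proposition~\ref{prop:gen}.

Successive mutations \cite{Bon} thus give an exact triangle $P'\rightarrow P\rightarrow P''$. Here $P''$ lies in the triangulated subcategory generated by $\mathcal{C}(w)$, and $\Hom(P',C[h])=0$ for all $C\in\mathcal{C}(w)$ and all $h$. By Proposition~\ref{prop:gen} again, $\HH(P',\K)=0$. Hence $P'=0$, and the collection is full.
\end{proof}

\section{Invertible polynomials and tilting objects}\label{sec:inv}

In this section, we pass to sums of chains and loops, and illustrate the construction.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Write $w=w^{(1)}+\cdots+w^{(t)}$ as a sum of chains and loops in disjoint variables. Its group $\Gamma$ is obtained from the direct sum of the groups $\Gamma^{(i)}$ by identifying their elements $s$. So a sum $\gamma^{(1)}+\cdots+\gamma^{(t)}$ lies in $\ZZ s$ if and only if every summand does. For external tensor products, the K\"unneth formula gives
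$$\Hom\Big(\bigotimes_iC_i,\bigotimes_iC_i'[h]\Big)\simeq\bigoplus_{h_1+\cdots+h_t=h}\ \bigotimes_i\Hom(C_i,C_i'[h_i]).$$
Hence the products with $C_i\in\mathcal{C}(w^{(i)})$, ordered lexicographically, form a strong exceptional collection. By Proposition~\ref{prop:gen}, they generate the same thick subcategory as the modules $\K(\gamma)$. The proof of Theorem~\ref{thm:main} then shows that the collection is full.

Its direct sum is a tilting object. The endomorphism algebra $\Lambda$ has an acyclic quiver, and hence finite global dimension. The equivalence follows from Keller's theorem \cite[Theorem~4.3]{Kel}, which identifies an algebraic triangulated category generated by a tilting object with the perfect derived category of its endomorphism algebra.
\end{proof}

For $x^p+y^q+z^r$, all tiles are monomers, and we recover the cuboid of \cite{KLM}. In the two examples below, every term has weight zero and no cancellation occurs. So the terms count the morphisms.

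\begin{exm}
Let $w=x_1^2x_2+x_2^2x_1$. The collection consists of $F_1$, $K=N_1\otimes N_1$, $X_1$ and $Y'$. Each of $F_1$ and $K$ has two terms to $Y=X_1\oplus Y'$, of which one is straight. There is a one-dimensional space of morphisms from $F_1$ to each of $K$, $X_1$ and $Y'$, and from $K$ to each of $X_1$ and $Y'$. There are no other morphisms between distinct members. This is the Cartan matrix of a quiver of type $D_4$; compare \cite{HS}.
\end{exm}

\begin{exm}
Let $w=x_1^2x_2+x_2^2x_3+x_3^2x_1$. Besides $Z$, the words are
$$K=N_1\otimes N_1\otimes N_1,\qquad B_v=F_v\otimes N_1,\qquad U_i=N_1\otimes H^+T_i^+,$$
and the words $V_i$ with the down domino $H^-T_i^-$ and with $N_1$ at site $2$. Here $v=1,2$ and $i=0,1$. The dimensions of the Hom spaces, from rows to columns, are as follows.
$$\begin{array}{c|cccccccc}
&V_0&V_1&Z&B_1&K&B_2&U_0&U_1\\ \hline
V_0&1&0&0&0&1&1&0&1\\
V_1&&1&1&1&1&1&0&1\\
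Z&&&1&0&0&1&0&1\\
B_1&&&&1&1&1&1&1\\
K&&&&&1&1&1&1\\
B_2&&&&&&1&1&1\\
U_0&&&&&&&1&0\\
U_1&&&&&&&&1
\end{array}$$
The only term that is not straight goes from $Z$ to $B_2$. The symmetrized Euler form has a radical of rank two, as for the tubular weighted projective line of type $(3,3,3)$.
\end{exm}

\end{document}
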